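\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\RN}{\R^n}
\newcommand{\LMP}{L^m_p(\RN)}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ac}{\mathcal A}
\newcommand{\ve}{\varepsilon}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\title{Sobolev $L^m_p$-functions on arbitrary subsets of $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
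\begin{document}
\maketitle

\begin{abstract}
Let $1<p<\infty$ and $p>n/m$. We describe the restriction of the homogeneous Sobolev space $\LMP$ to an arbitrary set $E\subset\RN$. The criterion involves only divided differences on at most $k(m,n)$ points of $E$ and their Peano kernels. For finite $E$ the trace norm is equivalent to the $\ell_p$-norm of at most $C\,\#E$ such differences. Every $E$ admits a linear extension operator whose norm is bounded in terms of $m,n,p$ alone.
\end{abstract}

\tableofcontents

\section{Introduction.}

Let $m,n$ be positive integers. The space $\LMP$ consists of the real functions on $\RN$ whose distributional derivatives of order $m$ lie in $L_p(\RN)$. Its seminorm is
$$
\|F\|_{\LMP}:=\|\nabla^mF\|_p,\qquad
\nabla^mF:=\Big(\sum_{|\alpha|=m}(D^\alpha F)^2\Big)^{1/2}.
$$
Throughout the paper
\begin{equation}\label{range}
1<p<\infty,\qquad p>n/m,
\end{equation}
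and $p'=p/(p-1)$. Among the exponents in $(1,\infty)$, these are exactly the ones for which all functions in $\LMP$ have continuous representatives. For $E\subset\RN$ and $f:E\to\R$ put
$$
\|f\|_{\LMP|_E}:=\inf\{\|F\|_{\LMP}:F\in\LMP\cap C(\RN),\ F|_E=f\}.
$$
The trace space $\LMP|_E$ consists of the functions for which this quantity is finite.

\begin{problem}\label{PR}
Find the order of magnitude of $\|f\|_{\LMP|_E}$ from the values of $f$ and the geometry of $E$. Can an almost optimal extension depend linearly on $f$?
\end{problem}

For $m=n=2$, $p>2$ and finite $E$, Shvartsman \cite{S} answered the first question by a criterion involving Menger curvature. We answer both questions in the whole range \eqref{range}, for arbitrary sets.

Let $\Pc_j$ be the space of polynomials of degree at most $j$. Distances and diameters are measured in the uniform norm, and $|z|$ is the Euclidean norm. A \emph{divided difference} is a nonzero functional
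$$
\lambda(f)=\sum_{x\in S}c_xf(x)\qquad(S\text{ finite, all }c_x\ne0)
$$
which vanishes on $\Pc_{m-1}$. Let $\Lambda_k(E)$ be the set of divided differences with $S\subset E$ and $\#S\le k$. Put $\omega_\alpha(z):=z^\alpha/|z|^n$ and $O_\lambda:=\{y:\dist(y,S)\le\diam S\}$. The \emph{Peano kernel} of $\lambda$ is
$$
K_\lambda(y):=\chi_{O_\lambda}(y)\sum_{|\alpha|=m}\Big|\sum_{x\in S}c_x\,\omega_\alpha(x-y)\Big|.
$$
By \eqref{range}, $K_\lambda\in L_{p'}(\RN)$. For a classical divided difference on the line, $K_\lambda$ is a multiple of the corresponding B-spline.

Our main result is the following trace criterion.

\begin{theorem}\label{MAIN}
There is an integer $k=k(m,n)$ such that for every $p$ satisfying \eqref{range}, every $E\subset\RN$ and every $f:E\to\R$,
$$
\|f\|_{\LMP|_E}\sim\Nc(f):=\sup\frac{\sum_i|\lambda_i(f)|}{\big\|\sum_iK_{\lambda_i}\big\|_{p'}}.
$$
The supremum is over all finite families $\{\lambda_i\}$ in $\Lambda_k(E)$, with $\sup\emptyset=0$. In particular, $f\in\LMP|_E$ if and only if $\Nc(f)<\infty$. The constants of the equivalence depend only on $m,n,p$.
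\end{theorem}

For a finite set, one short list of divided differences serves all functions.

\begin{theorem}\label{SPARSE}
For every finite $E\subset\RN$ there are $\lambda_1,\dots,\lambda_M\in\Lambda_k(E)$, with $M\le C\,\#E$, such that
$$
\|f\|^p_{\LMP|_E}\sim\sum_{i=1}^M|\lambda_i(f)|^p\qquad\text{for all }f:E\to\R.
$$
The constant $C$ and the constants of the equivalence depend only on $m,n,p$.
\end{theorem}

The order of $M$ is optimal, since a dimension count gives $M\ge\#E-\dim\Pc_{m-1}$.

\begin{theorem}\label{LIN}
For every $E\subset\RN$ there is a linear extension operator $T:\LMP|_E\to\LMP$ whose norm is bounded by a constant depending only on $m,n,p$.
\end{theorem}

The next remarks compare these theorems with earlier work.

\begin{remark}
Let $p>n$. The cases $m=1$ and $n=1$ of Problem \ref{PR} are treated in \cite{S2,S3}. For $m=n=2$ and finite sets, Theorem \ref{LIN} is due to Israel \cite{I} and Theorem \ref{SPARSE} to Shvartsman \cite{S}. Fefferman, Israel and Luli \cite{FIL} proved Theorem \ref{LIN} for all $m$ and all $p>n$. They also gave a formula with $C\,\#E$ functionals, but these may depend on many points through auxiliary functionals called assists. They asked whether the assists can be removed, and proposed the study of the range $p>n/m$. Theorem \ref{SPARSE} removes the assists, and all three theorems cover that range.
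\end{remark}

\begin{remark}
For $p\le n$, apart from the Hilbert space case $p=2$ of Theorem \ref{LIN}, the only results for general sets that we know of concern $m=n=2$. After partial results in \cite{CI,DFRS}, Yang, Yuan and Zhao \cite{YYZ} recently proved Theorems \ref{SPARSE} and \ref{LIN} for $L^2_p(\R^2)$, $1<p<2$. They use a linear extension theorem for scalar functions on weighted trees, also proved by Jiang and Luli \cite{JL}. The cases $n\ge3$ and $m\ge3$ are left open in \cite[Remark 1.7]{YYZ}.
\end{remark}

\begin{remark}
Our number $k(m,n)$ is large. For $m=n=2$ the papers \cite{S,YYZ} obtain the sharp number six in Theorem \ref{SPARSE}, and we do not recover it. Our proof uses a separation argument and gives no efficient algorithm. The case $p=1$ is not treated.
\end{remark}

\section{Plan of the proof of Theorem \ref{MAIN}.}

In {\bf Section 3} we bound a divided difference by the integral of its Peano kernel against a maximal function. This gives the necessity.

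As in \cite[Section 8]{S}, the sufficiency passes through a selection problem in which a function $g\in L_p$ majorizes the derivatives of the extension. Once $g$ is fixed, this is a problem in a supremum norm.

In {\bf Section 4} we solve it on a tree whose vertices carry norms on a finite dimensional space. We prove a linear finiteness principle, assuming that along each branch the norms are diagonal with monotone ratios. This is the main step. Induction on the dimension, labels, and Helly's theorem come from the theory of Lipschitz selections and $C^m$ extension \cite{S1,F,FS,CFIK}. Here a label may rise and fall any number of times along a branch. Lemma \ref{STAB} lets us restart the construction without accumulating constants.

In {\bf Section 5} we apply this result to polynomials on a tree of chains of dyadic cubes, and obtain an extension operator depending on $g$. A tree of such chains, built from spline partitions of unity, appears in \cite[Section 3]{YYZ}.

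In {\bf Section 6} we remove the dependence on $g$ by a convexity argument in the manner of Pietsch and Maurey. This proves Theorems \ref{MAIN} and \ref{LIN}.

In {\bf Section 7} we prove Theorem \ref{SPARSE}, using the lacunae of \cite{S} and spectral sparsification \cite{BSS,CHS}. Sparsification was proposed for this purpose in \cite{FIL}, following Klartag and Naor, and was used in the plane in \cite{S,YYZ}.

\section{Theorem \ref{MAIN}: necessity.}

Except in Section 4, the letter $C$ denotes constants depending only on $m,n,p$, unless stated otherwise. Cubes are closed and have edges parallel to the axes. We write $\delta_Q$ for the side length of $Q$ and $tQ$ for its concentric dilate. The Hardy--Littlewood maximal operator is denoted by $\Mc$.

\begin{lemma}\label{NEC}
For every divided difference $\lambda$ there is a positive linear operator $\Ac_\lambda$ such that $\Ac_\lambda g\le C\Mc g$ a.e. on $O_\lambda$ for all $g\ge0$, and
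$$
|\lambda(F)|\le\int K_\lambda\,\Ac_\lambda(\nabla^mF),\qquad F\in\LMP.
$$
\end{lemma}

\begin{proof}
Let $d=\diam S$, and let $Q\supset O_\lambda$ be a cube of side $3d$. We use two forms of Sobolev's integral representation \cite[\S1.1.10]{M}. First, there is $P\in\Pc_{m-1}$ such that for $|\beta|<m$ and a.e. $y\in Q$,
$$
|D^\beta(F-P)(y)|\le C\int_Q|y-z|^{m-|\beta|-n}\,\nabla^mF(z)\,dz.
$$
Second, every compactly supported $G\in\LMP$ satisfies $G=\sum_{|\alpha|=m}c_\alpha\,\omega_\alpha*D^\alpha G$, where $c_\alpha$ depends only on $\alpha$ and $n$. By \eqref{range} both sides are continuous, so this identity holds everywhere.

Choose a smooth $\chi$ supported in $O_\lambda$, equal to $1$ on $S$, with $|D^\beta\chi|\le Cd^{-|\beta|}$ for $|\beta|\le m$. Put $G=\chi(F-P)$, so that $\lambda(G)=\lambda(F)$. The first representation gives $\nabla^mG\le\chi_{O_\lambda}\Ac_\lambda(\nabla^mF)$, where
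$$
\Ac_\lambda g(y):=Cg(y)+\frac Cd\int_Q|y-z|^{1-n}g(z)\,dz.
$$
This is at most $C\Mc g(y)$ for a.e. $y\in Q$. Now apply $\lambda$ to the second representation.
\end{proof}

In particular, $K_\lambda$ is a nonzero element of $L_{p'}$. If $F|_E=f$, the lemma and the maximal theorem give
$$
\sum_i|\lambda_i(f)|\le C\int\Big(\sum_iK_{\lambda_i}\Big)\Mc(\nabla^mF)\le C\Big\|\sum_iK_{\lambda_i}\Big\|_{p'}\|F\|_{\LMP}.
$$
Hence
\begin{equation}\label{nec}
\Nc(f)\le C\|f\|_{\LMP|_E}.
\end{equation}

\section{Linear selections on ordered trees.}

\subsection{The selection theorem.}

Let $\Tc$ be a finite tree with root $o$. We write $v^-$ for the parent of $v$, and $\Tc_u$ for the set consisting of $u$ and its descendants. For $v\in\Tc_u$, the path from $u$ to $v$ is $[u,v]$, and $(u,v]:=[u,v]\setminus\{u\}$. A \emph{branch} is a path from $o$ to a leaf. Let $V$ be a real vector space of dimension $D$, with a norm $|\cdot|_v$ for every $v\in\Tc$.

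\begin{definition}\label{ORD}
Let $H\ge1$. The tree is \emph{$H$-ordered} if for every branch $B$ there are linear coordinates $x_1,\dots,x_D$ on $V$ and numbers $\rho_i(v)>0$, $v\in B$, such that
$$
H^{-1}[x]_v\le|x|_v\le H[x]_v,\qquad [x]_v:=\max_i\rho_i(v)|x_i|,
$$
and each ratio $\rho_i(v)/\rho_{i+1}(v)$ is nondecreasing as $v$ moves away from the root.
\end{definition}

The coordinates and the numbers $\rho_i$ may depend on the branch. We assume that $\Tc$ is $H$-ordered and fix them for each branch. In this section constants depend only on $D$ and $H$.

Let $I$ be a finite set of \emph{constraints}. Each $\iota\in I$ has a vertex $v_\iota$ and a functional $\nu_\iota\in V^*$. Put $I_u:=\{\iota:v_\iota\in\Tc_u\}$. A \emph{field} is a $V$-valued function on a set of vertices. For a field $P$ on $\Tc_u$, a set $S\subset I_u$ and data $y\in\R^I$, define the energy
$$
\Ec_u^S(P,y):=\max\Big\{\max_{v\in\Tc_u\setminus\{u\}}|P_v-P_{v^-}|_v,\ \max_{\iota\in S}|\nu_\iota(P_{v_\iota})-y_\iota|\Big\}.
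$$
We call $|P_v-P_{v^-}|_v$ the \emph{increment} of $P$ at $v$. The following are seminorms on $V\times\R^I$:
$$
N_u^S(X,y):=\min_{P_u=X}\Ec_u^S(P,y),\qquad N_{u,\ell}:=\max_{S\subset I_u,\ \#S\le\ell}N_u^S,\qquad N_u:=N_u^{I_u}.
$$
We also put $\|y\|_\ell:=\max_{\#S\le\ell}\inf_XN_o^S(X,y)$.

\begin{theorem}\label{TREE}
There are constants $\ell^*,C$ and a linear map $(X,y)\mapsto P$ from $V\times\R^I$ to fields on $\Tc$ such that $P_o=X$ and
$$
\Ec_o^I(P,y)\le C\,N_{o,\ell^*}(X,y).
$$
\end{theorem}

For $D=0$ this holds with $\ell^*=C=1$. For the rest of the section let $D\ge1$, and assume the theorem in dimension $D-1$ for all $H$.

\subsection{Tame regions.}

For any seminorm $N$ on a finite dimensional space there are finitely many linear functionals $\varphi_b$ with
\begin{equation}\label{poly}
\tfrac12N\le\max_b|\varphi_b|\le N.
\end{equation}
We begin with a linear version of Helly's theorem.

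\begin{lemma}\label{HELLY}
Let $Z$ be a finite dimensional space and $\{N_a\}$ a finite family of seminorms on $V\times Z$. There is a linear map $e:Z\to V$ such that
$$
\max_aN_a(e(z),z)\le2(D+1)\max_{\#A\le D+1}\ \inf_{X\in V}\ \max_{a\in A}N_a(X,z).
$$
\end{lemma}

\begin{proof}
Using \eqref{poly}, replace the seminorms by functionals $\nu_b(X)-c_b(z)$. Among the $\nu_b$ choose a basis $\nu_1,\dots,\nu_d$ of their span whose determinant has the largest modulus. Choose a linear $e$ with $\nu_b(e(z))=c_b(z)$ for $b\le d$. For any pair $(\nu,c)$ of the family, Cramer's rule gives $\nu=\sum_{b\le d}t_b\nu_b$ with $|t_b|\le1$. For every $X$,
$$
\nu(e(z))-c(z)=\nu(X)-c(z)-\sum_{b\le d}t_b\big(\nu_b(X)-c_b(z)\big).
$$
The right side has at most $D+1$ terms, and the lemma follows.
\end{proof}

In particular, for every $u$ and $\ell$ there is a linear map $e_{u,\ell}:\R^I\to V$ with
\begin{equation}\label{fresh}
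N_{u,\ell}(e_{u,\ell}(y),y)\le2(D+1)\|y\|_{(D+1)\ell}.
\end{equation}

A \emph{region with top $u$} is a nonempty set $R\subset\Tc_u$ which contains $[u,v]$ whenever it contains $v$. Let $R^+$ consist of the vertices of $R$ and their children, and let $\partial R:=R^+\setminus R$. The sets $\Tc_v$, $v\in\partial R$, partition $\Tc_u\setminus R$.

Let $r$ be a positive integer. We call $R$ \emph{$r$-tame} if for every $\ell\ge1$ there is a linear map $(X,y)\mapsto(P_v)_{v\in R}$ such that $P_u=X$ and
\begin{equation}\label{tame}
\max\{|P_v-P_{v^-}|_v,\ N_{v,\ell}(P_v,y)\}\le r\,N_{u,r\ell}(X,y),\qquad v\in R\setminus\{u\}.
\end{equation}
We say \emph{tame} when $r$ depends only on $D$ and $H$. A subregion of an $r$-tame region with the same top is $r$-tame.

\begin{lemma}\label{GLUE}
Let $R,R'$ be regions with the same top, and let $R$ be $r$-tame. Then $R^+$ is $2(D+1)r$-tame. If $R'\cap\Tc_v$ is $r'$-tame for every $v\in R'\cap\partial R$, then $R'$ is $2(D+1)rr'$-tame.
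\end{lemma}

\begin{proof}
Construct $P$ on $R$ with $(D+1)\ell$ in place of $\ell$. For $v\in\partial R$, apply Lemma \ref{HELLY} to the seminorms $\max\{|X'-X|_v,N_v^S(X',y)\}$, $\#S\le\ell$, with unknown $X'$ and parameter $z=(X,y)$. Define $P_v$ by substituting $X=P_{v^-}$ into the resulting map. The left side of \eqref{tame} is then at most $2(D+1)N_{v^-,(D+1)\ell}(P_{v^-},y)$. This proves the first assertion. For the second, use the first with $r'\ell$ in place of $\ell$, and continue from each $v\in R'\cap\partial R$ with initial value $P_v$.
\end{proof}

\subsection{Labels.}

Let $x\ne0$ and let $v$ lie on a branch $B$. Denote by $j_B(v,x)$ the least $i$ with $\rho_i(v)|x_i|=[x]_v$. The \emph{label} of $x$ at $v$ is
$$
j(v,x):=\max_{B\ni v}j_B(v,x),\qquad j(v,0):=0.
$$

To a vertex $u$ and a vector $\xi\ne0$ we associate $j:=j(u,\xi)$ and two functions on $\Tc_u$:
\begin{equation}\label{at}
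a(v):=|\xi|_u\sup_{\dim Y=j}\ \inf_{x\in Y\setminus\{0\}}\frac{|x|_v}{|x|_u},\qquad t(v):=\sum_{w\in(u,v]}\frac1{a(w)}.
\end{equation}
Here $Y$ runs over subspaces of $V$. On any branch through $v$, the ratios $\rho_i(v)/\rho_i(u)$ are nonincreasing in $i$. So for the norms $[\,\cdot\,]$ the sup-inf in \eqref{at} equals $\rho_j(v)/\rho_j(u)$. Indeed, the span of the first $j$ basis vectors attains this value, and every $Y$ meets the span of the last $D-j+1$ nontrivially. Therefore, on every branch through $v$,
\begin{equation}\label{arho}
H^{-3}a(v)\le[\xi]_u\,\rho_j(v)/\rho_j(u)\le H^3a(v).
\end{equation}
Put $\gamma:=2H^8$ and $\ve:=1/(4DH^2\gamma)$.

\begin{lemma}\label{PERS}
Let $Z$ be a field on $[u,v]$ with $Z_u=\xi$, and let
$$
s:=\sum_{w\in(u,v]}|Z_w-Z_{w^-}|_w/a(w).
$$

(i) Let $B$ be a branch through $v$ and $i=j_B(u,\xi)$. Then $\rho_i(w)|\xi_i|\ge H^{-3}a(w)$ on $[u,v]$. If $s\le1/\gamma$, then $|(Z_v)_i|\ge|\xi_i|/2$ and $|Z_v|_v\ge a(v)/\gamma$.

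(ii) If $j(v,Z_v)\ge j$, then $|Z_v|_v\le\gamma(1+s)\,a(v)$.
\end{lemma}

\begin{proof}
(i) Since $i\le j$ and $\rho_i(u)|\xi_i|=[\xi]_u$, the first inequality follows from \eqref{arho}. It gives
$$
|(Z_v)_i-\xi_i|\le\sum_{w\in(u,v]}H|Z_w-Z_{w^-}|_w/\rho_i(w)\le H^4s\,|\xi_i|,
$$
and the other two inequalities follow.

(ii) On some branch through $v$ we have $[Z_v]_v=\rho_i(v)|(Z_v)_i|$ with $i\ge j$. For $w\in[u,v]$,
$$
\rho_i(v)/\rho_i(w)\le\rho_j(v)/\rho_j(w)\le H^6a(v)/a(w).
$$
Write $Z_v=\xi+\sum_w(Z_w-Z_{w^-})$ and use $a(u)=|\xi|_u$. This gives $[Z_v]_v\le H^7(1+s)a(v)$.
\end{proof}

We also need a discrete form of Levinson's perturbation theorem \cite{L}.

\begin{lemma}\label{LEV}
Let $[u,v]$ lie on a branch with coordinate basis $e_1,\dots,e_D$. Let $A_w$, $w\in(u,v]$, be operators on $V$ whose norms with respect to $[\,\cdot\,]_w$ have sum at most $1/(4D)$. Put $G_u=\Id$ and $G_w=G_{w^-}(\Id-A_w)$. Then there are linear coordinates $\tilde x_1,\dots,\tilde x_D$ on $V$ such that
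$$
\Big[G_w^{-1}x-\sum_i\tilde x_ie_i\Big]_w\le\frac13\max_i\rho_i(w)|\tilde x_i|,\qquad x\in V,\ w\in[u,v].
$$
\end{lemma}

\begin{proof}
Fix $i$, and let $\pi$ be the projection onto the first $i$ coordinates. Consider the equation
$$
Z_w=e_i+\sum_{w'\in(u,w]}(\Id-\pi)A_{w'}Z_{w'}-\sum_{w'\in(w,v]}\pi A_{w'}Z_{w'},\qquad w\in[u,v].
$$
Along the path, $[(\Id-\pi)x]_w/\rho_i(w)$ is nonincreasing and $[\pi x]_w/\rho_i(w)$ is nondecreasing. So the linear part of the right side has norm at most $1/(4D)$ with respect to $\max_w[Z_w]_w/\rho_i(w)$. Hence there is a solution $Z^i$ with $[Z^i_w-e_i]_w\le\rho_i(w)/(3D)$. It satisfies $Z^i_w-Z^i_{w^-}=A_wZ^i_w$, that is, $Z^i_w=G_w^{-1}Z^i_u$. Summing over $i$ gives the asserted inequality for $x=\sum_i\tilde x_iZ^i_u$. Its case $w=u$ shows that the vectors $Z^i_u$ form a basis.
\end{proof}

\subsection{Reduction of the dimension.}

A \emph{null field} on $\Tc_u$ is a field $\Phi$ with $\Ec_u^{I_u}(\Phi,0)\le1$. Where a null field is large, we can divide out its direction.

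\begin{lemma}\label{PIECE}
Let $\Phi$ be a null field on $\Tc_u$ with $\xi:=\Phi_u\ne0$, and let $j,a,t$ be associated with $(u,\xi)$. Then the region
$$
R:=\{v\in\Tc_u:\ t(v)\le\ve\ \text{ and }\ j(w,\Phi_w)\ge j\text{ for all }w\in[u,v]\}
$$
is tame.
\end{lemma}

\begin{proof}
For each $v\in R$ choose a branch $B\ni v$, let $i=j_B(u,\xi)$, and put $\mu_v(x):=x_i/(\Phi_v)_i$. By Lemma \ref{PERS}(i),
\begin{equation}\label{mu}
\mu_v(\Phi_v)=1,\qquad|\mu_v(x)|\le\gamma|x|_w/a(w)\quad\text{for all }w\in[u,v].
\end{equation}
For $v\ne u$ put $A_vx:=\mu_v(x)(\Phi_v-\Phi_{v^-})$. The norm of $A_v$ with respect to $|\cdot|_v$ is at most $\gamma/a(v)\le1/4$. Define $G_u=\Id$ and $G_v=G_{v^-}(\Id-A_v)$. Then $G_v\Phi_v=\xi$ on $R$. Put $|x|'_v:=|G_v^{-1}x|_v$, and give $\bar V:=V/\R\xi$ the corresponding quotient norms.

\emph{Step 1. With these norms on $\bar V$, the tree $R$ is $C$-ordered.} Let $v\in R$, let $B\ni v$ be a branch of $\Tc$, and let $i=j_B(u,\xi)$. Since $H^2\gamma\,t(v)\le1/(4D)$, Lemma \ref{LEV} applies. It gives
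$$
|x|'_w\sim\max_h\rho_h(w)|\tilde x_h|,\qquad w\in[u,v].
$$
For $w=u$ and $x=\xi$ it also gives $|\tilde\xi_i|\ge|\xi_i|/2$. By both parts of Lemma \ref{PERS},
$$
|\xi|'_w=|\Phi_w|_w\le2\gamma a(w)\le C\rho_i(w)|\tilde\xi_i|.
$$
So the projection $x\mapsto x-\tilde x_i\xi/\tilde\xi_i$ onto the hyperplane $\{\tilde x_i=0\}$ has norm at most $C$ for every $|\cdot|'_w$, $w\in[u,v]$. It identifies $\bar V$ with this hyperplane, and the coordinates $\tilde x_h$ and numbers $\rho_h$, $h\ne i$, satisfy Definition \ref{ORD}.

\emph{Step 2. A modified energy.} Fix $\ell$. Apply \eqref{poly} to every $N_v^S$ with $v\in R$, $S\subset I_v$ and $\#S\le\ell$. We obtain finitely many \emph{derived constraints} $(v,\nu,c)$, corresponding to functionals $\nu(X)-c(y)$. Since $\Phi$ is a null field, each has $|\nu(\Phi_v)|\le1$.

We look for $P=X+Z$, where $Z$ is a field on $R$ with $Z_u=0$. For a family $\Sigma$ of derived constraints, let $\Ec_\Sigma(Z)$ be the largest of the numbers
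$$
|Z_v-Z_{v^-}|_v\quad(v\in R\setminus\{u\}),\qquad|\nu(X+Z_v)-c(y)|\quad((v,\nu,c)\in\Sigma).
$$
Let $\Ec'_\Sigma(Z)$ be the largest of the corresponding numbers
$$
|(\Id-A_v)Z_v-Z_{v^-}|_v,\qquad|\nu(X+Z_v-\mu_v(Z_v)\Phi_v)-c(y)|.
$$
Corresponding numbers differ by at most $|\mu_v(Z_v)|$. By \eqref{mu} and $Z_u=0$, this is at most $\gamma\ve\,\Ec_\Sigma(Z)\le\Ec_\Sigma(Z)/4$. Hence $\Ec'_\Sigma\sim\Ec_\Sigma$ for every $\Sigma$.

\emph{Step 3. The quotient problem.} Put $Z'_v=G_vZ_v$. Then
$$
|Z'_v-Z'_{v^-}|'_v\sim|(\Id-A_v)Z_v-Z_{v^-}|_v.
$$
In terms of $Z'_v$, a modified constraint has the functional $(\nu-\nu(\Phi_v)\mu_v)\circ G_v^{-1}$ and the datum $c(y)-\nu(X)$. The functional vanishes on $\xi$, so it is defined on $\bar V$. The datum is linear in $(X,y)$.

Apply Theorem \ref{TREE} in $\bar V$ to these constraints, with initial value $0$, and let $\bar\ell$ be its finiteness number. Any $\bar\ell$ derived constraints come from a set $S$ of at most $\bar\ell\ell$ original constraints. A minimizer for $N_u^S(X,y)$, together with Step 2, shows that they can be met with energy at most $CN_{u,\bar\ell\ell}(X,y)$. We thus obtain a $\bar V$-valued field, linear in $(X,y)$, whose full energy is at most $CN_{u,\bar\ell\ell}(X,y)$.

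For each $v$, the quotient map $(V,|\cdot|'_v)\to\bar V$ has a linear right inverse of norm at most $2$. Lift the successive differences of the field by these inverses, starting from $Z'_u=0$. By Step 2, the field $P_v=X+G_v^{-1}Z'_v$ satisfies \eqref{tame}.
\end{proof}

\begin{lemma}\label{LIFE}
Let $\Phi$ be a null field on $\Tc_u$ with $\Phi_u\ne0$. Then the region
$$
R(\Phi):=\Big\{v\in\Tc_u:\sum_{w\in(u,v]}1/|\Phi_w|_w\le1\Big\}
$$
is tame. Here $1/0=\infty$.
\end{lemma}

\begin{proof}
Let $R$ be the region of Lemma \ref{PIECE}, and let $v\in\partial R$. Either $j(v,\Phi_v)<j$, or the label of $\Phi$ is at least $j$ on all of $[u,v]$ and $t(v)>\ve$. In the second case, $t(w)\le\ve+1/a(w)$ on $(u,v]$, so Lemma \ref{PERS}(ii) gives $|\Phi_w|_w\le\gamma(2a(w)+1)$. Therefore
$$
\sum_{w\in(u,v]}\frac1{|\Phi_w|_w}\ge\frac1{3\gamma}\sum_{w\in(u,v]}\min\Big\{\frac1{a(w)},1\Big\}\ge\frac\ve{3\gamma}.
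$$
Repeat the construction with $\Phi|_{\Tc_v}$ at every $v\in R(\Phi)\cap\partial R$, and so on. Along a path in $R(\Phi)$ the second case occurs at most $3\gamma/\ve$ times, and the first case cannot occur $D$ times in succession. So a bounded number of rounds exhausts $R(\Phi)$, and Lemma \ref{GLUE} applies.
\end{proof}

\subsection{The finiteness principle for zero data.}

\begin{lemma}\label{STAB}
There are constants $\ell_0\ge1$ and $C_0$ such that $N_u(\xi,0)\le C_0N_{u,\ell_0}(\xi,0)$ for all $u\in\Tc$ and $\xi\in V$.
\end{lemma}

\begin{proof}
We use induction on $j=j(u,\xi)$. The case $j=0$ is trivial. Suppose that the inequality holds, with constants $\ell_1\ge1$ and $C_1$, for all labels less than $j$. By homogeneity, it suffices to bound $N_u(\xi,0)$ when
$$
N_{u,(D+1)r\ell_1}(\xi,0)\le1.
$$
The integer $r=r(D,H)$ is specified in Step 1 below. Let $a,t$ be associated with $(u,\xi)$.

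Fix $v\in\Tc_u$. For $S\subset I_v$ with $\#S\le r\ell_1$, consider the convex set of values $P_v$ of fields with $P_u=\xi$ and $\Ec_u^S(P,0)\le1$. Any $D+1$ of these sets intersect. By Helly's theorem they have a common point $\xi^v$. Thus $N_{v,r\ell_1}(\xi^v,0)\le1$, and $\xi$ is joined to $\xi^v$ by a field on $[u,v]$ with increments at most $1$. Put $\kappa_v:=N_v(\xi^v,0)$. Since $\xi^u=\xi$, we have to bound $\kappa_u$.

\smallskip
\emph{Claim.} There is a constant $\kappa_*\ge48\gamma/\ve$ with the following property. If $t(v)\le\ve/4$ and $\kappa:=\kappa_v\ge\kappa_*$, then the region
$$
W:=\{w\in\Tc_v:t(w)-t(v)\le6\gamma/\kappa\}
$$
contains a vertex $w$ with $\kappa_w>2\kappa$.
\smallskip

The claim implies that $\kappa_u<\kappa_*$. Otherwise it produces vertices $v_0=u,v_1,v_2,\dots$ with $\kappa_{v_i}\ge2^i\kappa_u$ and $t(v_i)\le12\gamma/\kappa_u\le\ve/4$, which is impossible in a finite tree.

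To prove the claim, suppose that $\kappa_w\le2\kappa$ on $W$. Note that $t\le\ve/2$ on $W$.

\emph{Step 1. The region $W^+$ is tame.} For $w\in W$ there is a null field $\Phi$ on $\Tc_w$ with $\Phi_w=\xi^w/(2\kappa)$. Let $w'\in\Tc_w$ satisfy $t(w')-t(w)\le\ve/(4\kappa)$. Join $\xi$ to $\xi^w$ as above, and continue to $w'$ by $2\kappa\Phi$. For this field $s\le\ve$, so Lemma \ref{PERS}(i) gives
$$
|\Phi_{w'}|_{w'}\ge a(w')/(2\gamma\kappa).
$$
Hence these vertices $w'$ form a subregion of $R(\Phi)$, which is tame by Lemma \ref{LIFE}. Starting at $v$, at most $24\gamma/\ve+1$ rounds of such regions exhaust $W$. By Lemma \ref{GLUE}, $W^+$ is $r$-tame with $r$ depending only on $D$ and $H$. This is the integer $r$ used above.

\emph{Step 2. A better extension of $\xi^v$.} By Step 1 there is a field $P$ on $W^+$ with $P_v=\xi^v$, with increments at most $r$, and with $N_{w,\ell_1}(P_w,0)\le r$ for all $w$. Put
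$$
\theta_w:=\Big(1-\frac{\kappa\,(t(w)-t(v))}{6\gamma}\Big)_+.
$$
Then $\theta_v=1$, and $\theta=0$ on $\partial W$. Let $W_1$ be the region of all $w\in W^+$ such that $j(w',P_{w'})\ge j$ for every $w'\in(v,w]$. Define $\Psi_w:=\theta_wP_w$ on $W_1$.

Assume $\kappa_*\ge6\gamma r$, and let $w\in W_1\setminus\{v\}$. Join $\xi$ to $\xi^v$ and continue to $w$ by $P$. For this field
$$
s\le t(v)+r\big(6\gamma/\kappa+1/a(w)\big)\le2+r/a(w).
$$
Lemma \ref{PERS}(ii) gives $|P_w|_w\le\gamma(3a(w)+r)$. Also $|\theta_w-\theta_{w^-}|\le\min\{1,\kappa/(6\gamma a(w))\}$. Therefore
$$
|\Psi_w-\Psi_{w^-}|_w\le r+|\theta_w-\theta_{w^-}|\,|P_w|_w\le\kappa/2+(\gamma+1)r.
$$
Every constraint with vertex in $W_1$ satisfies $|\nu_\iota(\Psi_{v_\iota})|\le r$.

It remains to define $\Psi$ on $\Tc_w$ for $w\in\partial W_1$. If $w\notin W^+$, then $\Psi_{w^-}=0$, and we put $\Psi=0$ on $\Tc_w$. If $w\in W^+$, then $j(w,P_w)<j$. By the induction hypothesis, $\Psi_w:=\theta_{w^-}P_w$ extends to $\Tc_w$ with energy at most $C_1r$ for zero data. The increment at $w$ is at most $r$.

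The field $\Psi$ shows that $\kappa\le\kappa/2+(\gamma+1+C_1)r$. This is false if $\kappa_*$ is large enough, and the claim is proved.
\end{proof}

\subsection{Proof of Theorem \ref{TREE}.}

Fix $u\in\Tc$. Apply Auerbach's lemma to the seminorm $N_u(\cdot,0)$ modulo its kernel. We get a decomposition, linear in $x\in V$,
$$
x=x^0+\sum_{i=1}^db_i(x)\phi^i,\qquad d\le D,
$$
with $N_u(x^0,0)=0$, $N_u(\phi^i,0)=1$ and $|b_i(x)|\le N_u(x,0)$. Let $\Phi^i$ be a null field on $\Tc_u$ with $\Phi^i_u=\phi^i$. Put
$$
R_u:=\{u\}\cup\bigcup_iR(\Phi^i),\qquad\Psi^i_v:=\Big(1-\sum_{w\in(u,v]}1/|\Phi^i_w|_w\Big)_+\Phi^i_v.
$$
Then $\Psi^i_u=\phi^i$, $\Ec_u^{I_u}(\Psi^i,0)\le2$, and $\Psi^i=0$ outside $R_u$. For $v\in R(\Phi^i)$ we have $R(\Phi^i)\cap\Tc_v\subset R(\Phi^i|_{\Tc_v})$. So Lemmas \ref{LIFE} and \ref{GLUE}, with induction on the number of fields, show that $R_u^+$ is $r$-tame for some $r=r(D,H)$.

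Put $\ell^*:=(D+1)r\ell_0$, $C_2:=2(D+1)r$ and $N:=N_{o,\ell^*}(X,y)$. Note that $\|y\|_{\ell^*}\le N$. Suppose that $P_u$ has been defined, is linear in $(X,y)$, and satisfies
\begin{equation}\label{inv}
N_{u,\ell_0}(P_u,y)\le C_2N.
\end{equation}
This is true at the root, with $P_o=X$.

Let $e=e_{u,r\ell_0}(y)$ and $x=P_u-e$. By \eqref{fresh} and \eqref{inv}, $N_{u,\ell_0}(x,0)\le2C_2N$. By Lemma \ref{STAB}, $|b_i(x)|\le2C_0C_2N$. Moreover,
$$
N_{u,r\ell_0}(e+x^0,y)=N_{u,r\ell_0}(e,y)\le2(D+1)N.
$$
Tameness gives a field $Z$ on $R_u^+$, linear in $(X,y)$, with $Z_u=e+x^0$. Its increments and the numbers $N_{v,\ell_0}(Z_v,y)$ are at most $C_2N$. Define
$$
P:=Z+\sum_ib_i(x)\Psi^i\qquad\text{on }R_u^+.
$$
This field takes the prescribed value at $u$. Its increments, and its errors in the constraints with vertices in $R_u^+$, are at most $CN$. On $\partial R_u$ it equals $Z$, so \eqref{inv} holds there \emph{with the same constant} $C_2$. We repeat the construction from every vertex of $\partial R_u$ until the tree is exhausted. \qed

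\section{An extension operator adapted to a majorant.}

Let $E$ be finite and nonempty, and let $g\in L_p(\RN)$ be strictly positive. Put
$$
\|f\|_g:=\sup\Big\{|\lambda(f)|:\lambda\in\Lambda_k(E),\ \int K_\lambda g=1\Big\}.
$$
This supremum is finite. Indeed, fix a support $S$, and hence the set $O_\lambda$. By Lemma \ref{NEC}, the expression $\int K_\lambda g$ extends to a norm on the space of functionals carried by $S$ which vanish on $\Pc_{m-1}$.

\begin{proposition}\label{WEIGHT}
If $k=k(m,n)$ is large enough, there are a linear extension operator $T_g:\R^E\to C^\infty(\RN)$ and a function $W\ge0$ such that $\|W\|_p\le C\|g\|_p$ and
$$
\nabla^mT_gf(x)\le W(x)\qquad\text{whenever }x\in\RN\text{ and }\|f\|_g\le1.
$$
\end{proposition}

The proof occupies the rest of this section. In all estimates we assume that $\|f\|_g\le1$.

\subsection{The tree of chains.}

Fix $q$ with $\max\{1,n/m\}<q<p$, and put
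$$
g^*:=(\Mc g^q)^{1/q},\qquad g_Q:=\sum_{i\ge0}2^{-i}\Big(\frac1{|2^iQ|}\int_{2^iQ}g^q\Big)^{1/q}.
$$
Then $\|g^*\|_p\le C\|g\|_p$, and $g_Q\le Cg^*$ on $Q$. Also $g_Q\sim g_{Q'}$ when $\delta_Q\sim\delta_{Q'}$ and $\dist(Q,Q')\le C\delta_Q$. Since $q>n/m$, H\"older's inequality gives
\begin{equation}\label{hold}
\int_{32Q}|x-y|^{m-n}g(y)\,dy\le C\delta_Q^mg_Q,\qquad x\in9Q.
\end{equation}

Fix a cube $Q_0\supset E$. Let $\Dc_j$ be the tiling of $\RN$ by cubes of side $\delta_j=2^{-j}\delta_{Q_0}$ which subdivides $Q_0$. Choose $J\ge1$ such that $\#(E\cap9Q)\le1$ for all $Q\in\Dc_J$. The vertices of $\Tc$ are the chains
$$
v=(Q_1,\dots,Q_j),\qquad0\le j\le J,\quad Q_i\in\Dc_i,
$$
such that every $4Q_i$ meets $E$ and the cubes $2Q_1,\dots,2Q_j$ have a common point. The root is the empty chain, and $v^-$ is obtained by deleting the last cube. Write $|v|=j$ and $Q_v=Q_j$; for the root, $Q_o=Q_0$. Note that $Q_v\subset9Q_{v^-}$. Put
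$$
V:=\Pc_m,\qquad\sigma_v:=\delta_{Q_v}^m\,g_{Q_v},\qquad|P|_v:=\max_{Q_v}|P|/\sigma_v.
$$

This tree is $H$-ordered with $H=H(m,n)$. Indeed, given a branch, choose a point $x$ common to its cubes $2Q_i$, $i\ge1$. As coordinates take the Taylor coefficients at $x$, listed so that their degrees $d_1,d_2,\dots$ do not decrease. Then take $\rho_i(v)=\delta_{Q_v}^{d_i}/\sigma_v$.

We impose two kinds of constraints.

(a) For $v\in\Tc$ and $x\in E\cap9Q_v$: the functional $P\mapsto P(x)/\sigma_v$ at $v$, with datum $f(x)/\sigma_v$.

(b) For $|\alpha|=m$: the functional $P\mapsto D^\alpha P/g_{Q_0}$ at the root, with datum $0$.

The data vector $y$ is linear in $f$. Let $D=\dim\Pc_m$, take $\ell^*$ from Theorem \ref{TREE}, and put $k:=(D+1)\ell^*$. This number depends only on $m$ and $n$.

\begin{lemma}\label{SUB}
We have $\|y\|_k\le C$.
\end{lemma}

\begin{proof}
Any $k$ constraints involve a set $S\subset E$ with $\#S\le k$. Every divided difference $\lambda$ carried by $S$ has $O_\lambda\subset3Q_0$, so
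$$
|\lambda(f)|\le\sum_{|\alpha|=m}\int_{3Q_0}|\lambda(\omega_\alpha(\cdot-z))|\,g(z)\,dz.
$$
By the Hahn--Banach theorem there are functions $h_\alpha$ with $|h_\alpha|\le g\chi_{3Q_0}$ such that $\lambda(f)=\lambda(\sum_\alpha\omega_\alpha*h_\alpha)$ for all these $\lambda$. Hence for some $P^0\in\Pc_{m-1}$ the function $G=P^0+\sum_\alpha\omega_\alpha*h_\alpha$ equals $f$ on $S$.

Given a cube $Q$, split each $h_\alpha$ into its parts inside and outside $32Q$. On $9Q$, the contribution of the inner parts to $G$ is bounded by \eqref{hold}. The derivatives of order $m+1$ of $\omega_\alpha$ are $O(|z|^{-n-1})$. So the contribution of the outer parts has derivatives of order $m+1$ bounded on $9Q$ by $Cg_Q/\delta_Q$. Adding its Taylor polynomial to $P^0$, we obtain $P^Q\in\Pc_m$ with
$$
\max_{9Q}|G-P^Q|\le C\delta_Q^mg_Q.
$$
For $Q=Q_0$ the outer parts vanish, and $P^{Q_0}=P^0$. Thus the field $v\mapsto P^{Q_v}$ has energy at most $C$ for the chosen constraints.
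\end{proof}

Apply Theorem \ref{TREE} with $X=e_{o,\ell^*}(y)$. By \eqref{fresh} and Lemma \ref{SUB}, we obtain polynomials $P_v\in\Pc_m$, linear in $f$, such that
\begin{equation}\label{field}
\max_{Q_v}|P_v-P_{v^-}|\le C\sigma_v,\qquad\max_{E\cap9Q_v}|P_v-f|\le C\sigma_v,
\end{equation}
and $\nabla^mP_o\le Cg_{Q_0}$. We make two linear corrections, both of which preserve \eqref{field}. First, we delete the terms of degree $m$ from the expansion of $P_o$ at the center of $Q_0$. Second, if $|v|=J$, we add a constant to $P_v$ so that $P_v=f$ at the single point of $E\cap9Q_v$.

\subsection{The extension and its derivatives.}

For each $j$ let $\{\varphi_Q:Q\in\Dc_j\}$ be a smooth nonnegative partition of unity, with $\varphi_Q$ supported in $2Q$ and $|D^\beta\varphi_Q|\le C\delta_j^{-|\beta|}$ for $|\beta|\le m$. For $v=(Q_1,\dots,Q_j)$ put $\varphi_v:=\varphi_{Q_1}\cdots\varphi_{Q_j}$. We claim that
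\begin{equation}\label{prod}
\sum_{|v|=j}|D^\beta\varphi_v(x)|\le C\delta_j^{-|\beta|},\qquad|\beta|\le m.
\end{equation}
Indeed, the seminorm $\|\varphi\|_*:=\sum_{|\beta|\le m}\delta_j^{|\beta|}|D^\beta\varphi(x)|/\beta!$ is submultiplicative. For $i\le j$ we have $\sum_{Q\in\Dc_i}\|\varphi_Q\|_*\le1+C2^{i-j}$. The product of these bounds over $i\le j$ is at most $C$.

Define
$$
F_j:=P_o+\sum_{1\le|v|\le j}\varphi_v\,(P_v-P_{v^-}),\qquad T_gf:=F_J.
$$
Suppose that $\dist(x,E)<\delta_j$. Then $4Q$ meets $E$ whenever $Q\in\Dc_i$, $i\le j$ and $x\in2Q$. So for $|v|<j$ the number $\varphi_v(x)$ is the sum of $\varphi_w(x)$ over the children $w$ of $v$. The sum defining $F_j$ telescopes:
\begin{equation}\label{tel}
F_j=\sum_{|v|=j}\varphi_vP_v\quad\text{and}\quad\sum_{|v|=j}\varphi_v=1\qquad\text{on }\{\dist(\cdot,E)<\delta_j\}.
\end{equation}
Taking $j=J$, we see that $T_gf=f$ on $E$.

Let $1\le j\le J$ and $Q\in\Dc_j$. By \eqref{field}, \eqref{prod} and Markov's inequality,
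\begin{equation}\label{step}
\nabla^m(F_j-F_{j-1})\le Cg_Q\qquad\text{on }Q.
\end{equation}
The left side vanishes on $Q$ if $\dist(Q,E)>3\delta_j$.

Call $Q$ \emph{full} if $\dist(x,E)<\eta\delta_j$ for all $x\in Q$. By Markov's inequality we can fix $\eta=\eta(m,n)<1/2$ so that every full cube satisfies
\begin{equation}\label{full}
\max_Q|P|\le2\max_{E\cap2Q}|P|,\qquad P\in\Pc_m.
\end{equation}

\begin{lemma}\label{FULL}
If $Q\in\Dc_j$ is full, then $\nabla^mF_j\le Cg_Q$ on $Q$.
\end{lemma}

\begin{proof}
Consider the vertices $v$ with $|v|=j$ and $2Q_v\cap Q\ne\emptyset$. By \eqref{field}, each satisfies $|P_v-f|\le C\delta_j^mg_Q$ on $E\cap2Q$. By \eqref{full}, any two of these polynomials differ on $Q$ by at most $C\delta_j^mg_Q$. In view of \eqref{tel} and \eqref{prod}, it remains to show that $\nabla^mP_v\le Cg_Q$.

Let $|\alpha|=m$. By \eqref{full} and the theorems of Hahn--Banach and Carath\'eodory, $D^\alpha$ coincides on $\Pc_m$ with a functional $\lambda(P)=\sum_{x\in S}c_xP(x)$, where $S\subset E\cap2Q$, $\#S\le D+1$ and $\sum|c_x|\le C\delta_j^{-m}$. Then $\lambda\in\Lambda_k(E)$ and $O_\lambda\subset6Q$. By \eqref{hold}, $|\lambda(f)|\le\int K_\lambda g\le Cg_Q$. Hence $|D^\alpha P_v|\le|\lambda(f)|+|\lambda(P_v-f)|\le Cg_Q$.
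\end{proof}

Let $\mathcal H$ be the family of cubes $Q\in\Dc_1\cup\dots\cup\Dc_J$ which are not full and satisfy $\dist(Q,E)\le3\delta_Q$. Given $x$, use Lemma \ref{FULL} at the last level where $x$ lies in a full cube, and \eqref{step} at all later levels. If there is no such level, start from $\nabla^mF_0=0$. We obtain
$$
\nabla^mT_gf\le W:=Cg^*+C\sum_{Q\in\mathcal H}g_Q\chi_Q.
$$

For $Q\in\mathcal H$, the set $H_Q:=\{x\in Q:\dist(x,E)\ge\eta\delta_Q/2\}$ has measure at least $|Q|/C$. On this set $\dist(x,E)\sim\delta_Q$, so the sets $H_Q$ have bounded overlap. For every $\psi\ge0$,
$$
\sum_{Q\in\mathcal H}g_Q\int_Q\psi\le C\sum_{Q\in\mathcal H}\int_{H_Q}g^*\,\Mc\psi\le C\|g\|_p\|\psi\|_{p'}.
$$
Thus $\|W\|_p\le C\|g\|_p$, and Proposition \ref{WEIGHT} is proved. \qed

\section{Theorem \ref{MAIN}: sufficiency. The linear extension operator.}

\subsection{Finite sets.}

Let $E$ be finite. A \emph{scheme} consists of a linear extension operator $T:\R^E\to\LMP$, finitely many $\lambda_i\in\Lambda_k(E)$, and nonnegative functions $\tau_i$, such that for all $f$ and all vectors $z$,
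\begin{equation}\label{scheme}
\nabla^mTf\le\sum_i|\lambda_i(f)|\,\tau_i\quad\text{a.e.},\qquad\Big\|\sum_iz_i\tau_i\Big\|_p\le\|z\|_{\ell_p}.
\end{equation}
Its \emph{cost} is the function $\Gamma(h):=\sum_i(\int K_{\lambda_i}h)^p$, defined for $0\le h\in L_p(\RN)$.

\begin{proposition}\label{SCH}
There is a scheme with $\Gamma(h)\le C\|h\|_p^p$ for all $h\ge0$.
\end{proposition}

\begin{proof}
Let $\mathcal B:=\{h\ge0:\|h\|_p\le1\}$, with the weak topology. It is compact, and costs are continuous on it.

The costs form a convex set. Indeed, let $(T_a,\lambda_{a,i},\tau_{a,i})$ be finitely many schemes, and let $\theta_a>0$ have sum $1$. By H\"older's inequality, $(\sum_a\theta_aT_a,\ \theta_a^{1/p}\lambda_{a,i},\ \theta_a^{1/p'}\tau_{a,i})$ is a scheme. Its cost is $\sum_a\theta_a\Gamma_a$.

Suppose that no cost is less than a number $A$ everywhere on $\mathcal B$. Separate the set of costs from the open convex set $\{\varphi\in C(\mathcal B):\varphi<A\}$. This gives a Radon probability measure $\pi$ on $\mathcal B$ such that $\int\Gamma\,d\pi\ge A$ for every scheme. We show that $A\le C$.

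Since $L_p$ is separable, the inclusion $\mathcal B\to L_p$ is strongly measurable. It therefore defines an element of $L_p(\pi\times dx)$ of norm at most $1$. Choose a strictly positive $g$ with $\|g\|_p\le2$ and $g(x)\ge(\int h(x)^p\,d\pi(h))^{1/p}$ a.e. By Minkowski's inequality,
\begin{equation}\label{mink}
\int_{\mathcal B}\Big(\int K_\lambda h\Big)^pd\pi(h)\le\Big(\int K_\lambda g\Big)^p\qquad\text{for every }\lambda.
\end{equation}

By compactness, there are finitely many $\lambda_i\in\Lambda_k(E)$ with $\int K_{\lambda_i}g=1$ and $\|f\|_g\le2\max_i|\lambda_i(f)|$ for all $f$. Take $T_g$ and $W$ from Proposition \ref{WEIGHT}. By the Hahn--Banach theorem, for $|\alpha|=m$ and a.e. $x$,
$$
D^\alpha T_gf(x)=\sum_ic_i^\alpha(x)\lambda_i(f)\quad\text{for all }f,\qquad\sum_i|c_i^\alpha(x)|\le2W(x).
$$
The coefficients can be taken measurable, because a representation of least $\ell_1$-norm is attained on one of the finitely many linearly independent subfamilies of $\{\lambda_i\}$.

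Put $W_i:=\sum_\alpha|c_i^\alpha|$ and $\mu_i:=\int W_i(\sum_jW_j)^{p-1}$, and discard the indices with $\mu_i=0$. Then $\sum_i\mu_i\le C\|W\|_p^p\le C$. H\"older's inequality gives $\|\sum_iz_iW_i\|_p^p\le\sum_i\mu_i|z_i|^p$. Hence $(T_g,\ \mu_i^{1/p}\lambda_i,\ \mu_i^{-1/p}W_i)$ is a scheme. By \eqref{mink}, its cost satisfies $\int\Gamma\,d\pi\le\sum_i\mu_i\le C$.
\end{proof}

Take the scheme of Proposition \ref{SCH}. By duality, $\|\sum_iz_iK_{\lambda_i}\|_{p'}\le C\|z\|_{\ell_{p'}}$ for $z\ge0$. Test $\Nc(f)$ on the nonzero members of the family $\{z_i\lambda_i\}$, where $z_i=|\lambda_i(f)|^{p-1}$. Together with \eqref{scheme} and \eqref{nec}, this gives
\begin{equation}\label{chain}
\|f\|_{\LMP|_E}\le\|Tf\|_{\LMP}\le\Big(\sum_i|\lambda_i(f)|^p\Big)^{1/p}\le C\Nc(f)\le C\|f\|_{\LMP|_E}.
\end{equation}
Theorems \ref{MAIN} and \ref{LIN} are proved for finite sets.

\subsection{Arbitrary sets.}

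Let $E\subset\RN$ be arbitrary, and let $\Pc^0$ be the space of polynomials in $\Pc_{m-1}$ vanishing on $E$. Choose a finite $E_0\subset E$ such that every polynomial in $\Pc_{m-1}$ vanishing on $E_0$ belongs to $\Pc^0$. Let $\Pi_0$ be the orthogonal projection of $L_2([0,1]^n)$ onto $\Pc^0$. With the norm
$$
\|F\|_{\LMP}+\max_{E_0}|F|+\|\Pi_0F\|_{L_2([0,1]^n)},
$$
the space $\LMP$ is a reflexive Banach space on which point evaluations are continuous.

For each finite $E'$ with $E_0\subset E'\subset E$, let $T_{E'}$ be the operator in \eqref{chain}. Suppose that $\Nc(f)<\infty$. The functions $(\Id-\Pi_0)T_{E'}(f|_{E'})$ equal $f$ on $E'$, have seminorm at most $C\Nc(f)$, and are bounded in the above norm. Let $Tf$ be their weak limit along a fixed ultrafilter refining the order filter on the sets $E'$. Then $T$ is linear, $Tf=f$ on $E$, and $\|Tf\|_{\LMP}\le C\Nc(f)$. With \eqref{nec}, this proves Theorems \ref{MAIN} and \ref{LIN}. \qed

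\section{Refinement of the trace criterion: Theorem \ref{SPARSE}.}

Let $E$ be finite and nonempty. Formula \eqref{chain} has the required form, but may have too many terms. We compare it with a short list of functionals of unrestricted support, and then sparsify.

\subsection{Lacunae and a model of dimension $C\,\#E$.}

Let $W_E$ be the Whitney decomposition of $\RN\setminus E$. Following \cite[Section 4]{S}, distinct cubes $Q,Q'\in W_E$ belong to the same \emph{lacuna} if $10Q$, $90Q$, $10Q'$ and $90Q'$ have the same intersection with $E$. We use two facts from \cite[Proposition 4.11 and Corollary 5.4]{S}. The cubes of a lacuna meet at most $C(n)$ Whitney cubes outside it, and there are at most $C(n)\,\#E$ lacunae.

Let $\Omega_L$ be the closure of the union of the cubes of a lacuna $L$. All Whitney cubes sufficiently close to a point $x\in E$ satisfy $10Q\cap E=90Q\cap E=\{x\}$. Hence $\Omega_L$ contains at most one point of $E$, and such a point is interior to $\Omega_L$. The boundary of $\Omega_L$ is therefore covered by at most $C(n)$ Whitney cubes.

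\begin{lemma}\label{MODEL}
Let $\mathcal F\subset\LMP$ be a finite dimensional subspace. There are a linear map $\Pi:\mathcal F\to\LMP$ with $\Pi F=F$ on $E$, linear functionals $\xi_j$ on $\mathcal F$, and nonnegative functions $h_j,h_j^*$, where $1\le j\le M\le C\,\#E$, such that
$$
\nabla^m\Pi F\le\sum_j|\xi_j(F)|\,h_j\ \text{ a.e.},\qquad|\xi_j(F)|\le\int h_j^*\,\nabla^mF,
$$
$$
\Big\|\sum_jz_jh_j\Big\|_p\le C\|z\|_{\ell_p},\qquad\sum_j\Big|\int h_j^*g\Big|^p\le C\|g\|_p^p
$$
for all $F\in\mathcal F$, $z\in\R^M$ and $g\in L_p(\RN)$.
\end{lemma}

\begin{proof}
Let $\{\psi_Q\}$ be a Whitney partition of unity, with $\psi_Q$ supported in $Q^*=\frac98Q$. Let $P_QF\in\Pc_{m-1}$ be an averaged Taylor polynomial of $F$ on $Q^*$. By Poincar\'e's inequality,
$$
\|\nabla^m(\psi_Q(F-P_QF))\|_p\le C\|\nabla^mF\|_{L_p(Q^*)}.
$$
So $\sum_Q\psi_Q(F-P_QF)$ converges in $W^m_{p,loc}$, and hence locally uniformly. Its sum vanishes on $E$. Subtracting it from $F$, we get $\tilde F\in\LMP$ which equals $F$ on $E$ and $\sum_Q\psi_QP_QF$ off $E$. Moreover,
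$$
\|\nabla^m\tilde F\|_{L_p(\Omega_L)}\le C\|\nabla^mF\|_{L_p(\Omega_L^*)},
$$
where $\Omega_L^*$ is the union of the cubes $Q^*$ meeting $\Omega_L$. The sets $\Omega_L^*$ have bounded overlap.

Give $Y_L:=\{\tilde F|_{\Omega_L}:F\in\mathcal F\}$ the seminorm $\|\nabla^m\cdot\|_{L_p(\Omega_L)}$. Let $Y_L^0$ consist of those elements whose extension by zero belongs to $\LMP$ and vanishes on $E$. Suppose that $F=0$ on $E\cap\Omega_L$, and that $P_QF=0$ whenever $Q^*$ meets $\partial\Omega_L$. Then $\tilde F$ vanishes near $\partial\Omega_L$, so $\tilde F|_{\Omega_L}\in Y_L^0$. These are at most $C$ linear conditions, so $Y_L^0$ has codimension at most $C$.

Take an Auerbach basis of $Y_L/Y_L^0$ modulo its null space, add a basis of that null space, and lift each vector with least seminorm. This gives a projection $\pi_L$ of $Y_L$ with kernel $Y_L^0$ and norm at most $C$. Define $\Pi F:=\pi_L(\tilde F|_{\Omega_L})$ on each $\Omega_L$. It differs from $\tilde F$ by a finite sum of functions in $\LMP$ vanishing on $E$.

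The map $F\mapsto(D^\alpha\Pi F|_{\Omega_L})_{|\alpha|=m}$ has rank at most $C$. Choose an Auerbach basis of its range in $L_p(\Omega_L)$. Let $h_j$ be the pointwise lengths of the basis vectors, and let $\xi_j(F)$ be the coordinates. Then $|\xi_j(F)|\le C\|\nabla^mF\|_{L_p(\Omega_L^*)}$. The Hahn--Banach theorem gives the required $h_j^*$, supported in $\Omega_L^*$, with $\|h_j^*\|_{p'}\le C$. Collect these objects over all lacunae. The last two inequalities of the lemma follow from bounded overlap.
\end{proof}

\subsection{Sparsification.}

We use the following extension of \cite{BSS}.

\begin{theorem}[de Carli Silva, Harvey and Sato \cite{CHS}]\label{CHS}
Let $B_1,\dots,B_N$ be positive semidefinite $d\times d$ matrices with sum $B$, and let $0<\ve<1$. There are $s_i\ge0$, at most $Cd/\ve^2$ of them nonzero, such that $B\preceq\sum_is_iB_i\preceq(1+\ve)B$. Here $C$ is an absolute constant.
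\end{theorem}

For a matrix $U$, let $|U|$ be the matrix of the moduli of its entries, and let $\|U\|$ be its operator norm between $\ell_p$ spaces.

\begin{lemma}\label{SP}
Let $U$ be an $N\times M$ matrix and $V$ an $M\times N$ matrix, with $\|\,|U|\,\|\le A$ and $\|\,|V|\,\|\le A$. There is a nonnegative diagonal matrix $S$ with at most $CM$ nonzero entries such that
$$
\|S^{1/p}U\|\le C,\qquad\|VS^{1/p'}\|\le C,\qquad\|VSU-VU\|\le\tfrac12.
$$
Here $C$ depends only on $p$ and $A$.
\end{lemma}

\begin{proof}
Let $K=\left(\begin{smallmatrix}0&|V|\\|U|&0\end{smallmatrix}\right)$. There is a strictly positive vector $h$ with
$$
Kh\le Ch,\qquad K^{t}h^{p-1}\le Ch^{p-1}.
$$
This is the known converse of Schur's test, and it follows from Rubio de Francia's iteration. For $p\ge2$, the map $\mathcal Rh=Kh+(K^th^{p-1})^{1/(p-1)}$ is sublinear on nonnegative vectors and is bounded on $\ell_p$ by a constant $A'$. Take $h=\sum_{i\ge0}(2A')^{-i}\mathcal R^i\mathbf1$. For $p<2$, apply this to $K^t$ and $p'$, and raise the resulting vector to the power $p'-1$.

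Write $h=(a,b)\in\R^M\times\R^N$, and put
$$
\alpha_j=a_j^p,\qquad\beta_i=b_i^p,\qquad u_{ij}=\frac{U_{ij}a_j}{b_i\alpha_j},\qquad v_{ij}=\frac{V_{ji}b_i}{a_j\beta_i}.
$$
Division by $a$ and by $b$ identifies $\ell_p^M$ with $L_p(\alpha)$ and $\ell_p^N$ with $L_p(\beta)$. The matrices $U$ and $V$ become integral operators with kernels $u$ and $v$, and
\begin{equation}\label{schur}
\sum_j(|u_{ij}|+|v_{ij}|)\alpha_j\le C,\qquad\sum_i(|u_{ij}|+|v_{ij}|)\beta_i\le C.
\end{equation}
Let $z_i\in\R^{2M}$ have the entries $u_{ij}\alpha_j^{1/2}$, followed by the entries $v_{ij}\alpha_j^{1/2}$. By \eqref{schur} and Schur's test, $\sum_i\beta_iz_iz_i^t$ has spectral norm at most $C$. Apply Theorem \ref{CHS} to the $3M\times3M$ matrices
$$
B_i:=\beta_i\Big(z_iz_i^t\oplus\operatorname{diag}_j(|u_{ij}|+|v_{ij}|)\Big),
$$
and put $S=\operatorname{diag}(s_i)$.

The second block shows that \eqref{schur} remains true with $s_i\beta_i$ in place of $\beta_i$. Schur's test gives the first two assertions. It also shows that the operator corresponding to $V(S-\Id)U$ has norm at most $C$ on $L_1(\alpha)$ and on $L_\infty(\alpha)$. On $L_2(\alpha)$ this operator is unitarily equivalent to an off-diagonal block of $\sum_i(s_i-1)\beta_iz_iz_i^t$, so its norm there is at most $C\ve$. By the Riesz--Thorin theorem, its norm on $L_p(\alpha)$ is at most $C\ve^{\min\{2/p,2/p'\}}$. It remains to choose $\ve=\ve(p,A)$ small.
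\end{proof}

\subsection{Proof of Theorem \ref{SPARSE}.}

Take the scheme $(T,\lambda_i,\tau_i)$ of Proposition \ref{SCH}, and apply Lemma \ref{MODEL} to $\mathcal F=T(\R^E)$. Put $x(f):=(\xi_j(Tf))_j$ and $\lambda(f):=(\lambda_i(f))_i$. Since $\lambda_i(f)=\lambda_i(\Pi Tf)$, Lemma \ref{NEC} and \eqref{scheme} give
$$
|\lambda_i(f)|\le\sum_jU^+_{ij}|x_j(f)|,\qquad|x_j(f)|\le\sum_iV^+_{ji}|\lambda_i(f)|,
$$
where $U^+_{ij}:=\int K_{\lambda_i}\Ac_{\lambda_i}h_j$ and $V^+_{ji}:=\int h_j^*\tau_i$.

By \eqref{scheme} and Lemma \ref{MODEL}, $\|V^+\|\le C$. For $z\ge0$, Lemma \ref{NEC} and Proposition \ref{SCH} give
$$
\|U^+z\|_{\ell_p}^p\le C\,\Gamma\Big(\Mc\Big(\sum_jz_jh_j\Big)\Big)\le C\|z\|_{\ell_p}^p.
$$
Hence, by \eqref{chain},
$$
\|x(f)\|_{\ell_p}\sim\|\lambda(f)\|_{\ell_p}\sim\|f\|_{\LMP|_E}.
$$

Applying the Hahn--Banach theorem to each row, we find matrices $U,V$ with $|U|\le U^+$ and $|V|\le V^+$ such that $\lambda(f)=Ux(f)$ and $x(f)=V\lambda(f)$ for all $f$. Let $S$ be given by Lemma \ref{SP}. For $x=x(f)$ we have $VUx=x$, and therefore
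$$
\|x\|_{\ell_p}\le2\|VSUx\|_{\ell_p}\le C\|S^{1/p}Ux\|_{\ell_p}\le C\|x\|_{\ell_p}.
$$
Thus $\|f\|^p_{\LMP|_E}\sim\sum_is_i|\lambda_i(f)|^p$, and at most $C\,\#E$ of the numbers $s_i$ are nonzero. The corresponding functionals $s_i^{1/p}\lambda_i$ are the required divided differences. \qed

\begin{thebibliography}{99}
\bibitem{BSS} J. Batson, D. A. Spielman, N. Srivastava, Twice-Ramanujan sparsifiers, SIAM J. Comput. 41 (2012), 1704--1721.
\bibitem{CHS} M. K. de Carli Silva, N. J. A. Harvey, C. M. Sato, Sparse sums of positive semidefinite matrices, ACM Trans. Algorithms 12, no. 1; arXiv:1107.0088.
\bibitem{CFIK} J. Carruth, A. Frei-Pearson, A. Israel, B. Klartag, A coordinate-free proof of the finiteness principle for Whitney's extension problem, Rev. Mat. Iberoam. 36 (2020).
\bibitem{CI} J. Carruth, A. Israel, The Sobolev extension problem on trees and in the plane, arXiv:2406.12097.
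\bibitem{DFRS} M. Drake, C. Fefferman, K. Ren, A. Skorobogatova, Sobolev extension in a simple case, 2024.
\bibitem{F} C. Fefferman, A sharp form of Whitney's extension theorem, Ann. of Math. 161 (2005), 509--577.
\bibitem{FIL} C. Fefferman, A. Israel, G. K. Luli, Sobolev extension by linear operators, J. Amer. Math. Soc. 27 (2014), 69--145.
\bibitem{FS} C. Fefferman, P. Shvartsman, Sharp finiteness principles for Lipschitz selections, Geom. Funct. Anal. 28 (2018); arXiv:1801.00325.
\bibitem{I} A. Israel, A bounded linear extension operator for $L^{2,p}(\R^2)$, Ann. of Math. 178 (2013), 183--230.
\bibitem{JL} F. Jiang, G. K. Luli, Bounded linear Sobolev extension operators on weighted trees via martingales and complemented subspaces of $\ell_p$, arXiv:2612.23729.
\bibitem{L} N. Levinson, The asymptotic nature of solutions of linear systems of differential equations, Duke Math. J. 15 (1948), 111--126.
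\bibitem{M} V. G. Maz'ya, Sobolev Spaces, Springer, 1985.
\bibitem{S1} P. Shvartsman, On Lipschitz selections of affine-set valued mappings, Geom. Funct. Anal. 11 (2001), 840--868.
\bibitem{S2} P. Shvartsman, Sobolev $W^1_p$-spaces on closed subsets of $\R^n$, Adv. Math. 220 (2009); arXiv:0806.2430.
\bibitem{S} P. Shvartsman, Sobolev $L^2_p$-functions on closed subsets of $\R^2$, Adv. Math. 252 (2014). Statement numbers refer to arXiv:1210.0590.
\bibitem{S3} P. Shvartsman, Extension criteria for homogeneous Sobolev space of functions of one variable, arXiv:1812.00817.
\bibitem{YYZ} D. Yang, W. Yuan, Y. Zhao, Planar Sobolev extension and trace, arXiv:2612.16956.
\end{thebibliography}
\end{document}
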